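\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Essentially selfadjoint operators without hyperinvariant subspaces and essentially normal operators without invariant subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.}

\medskip

Lomonosov and Shulman proved that commuting essentially selfadjoint operators on a real Hilbert space have a common invariant subspace. They asked whether such an operator must have a hyperinvariant subspace, and whether essential normality suffices for an invariant one. We answer both questions in the negative, over the real and the complex field. For every non-increasing sequence $\omega_j>0$ with $\sum\omega_j/j=\infty$ there is a non-scalar operator $T$ without hyperinvariant subspaces such that $T-T^*$ is compact and $s_j(T-T^*)\le\omega_j$. Thus Macaev's condition for the existence of hyperinvariant subspaces is sharp. Further, a normal operator has a compact perturbation without invariant subspaces whenever its essential spectrum is connected, has an interior point and does not separate the plane.

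\section{Introduction}

{\bf Notations}: Hilbert spaces are separable, over $\mathbb K\in\{\mathbb R,\mathbb C\}$, and subspaces are closed. A set of operators is {\it transitive} if it has no non-trivial invariant subspace. A subspace is {\it hyperinvariant} for $T$ if it is invariant for the commutant of $T$. An operator $T$ is {\it essentially selfadjoint} if $T-T^*$ is compact, and {\it essentially normal} if $T^*T-TT^*$ is compact. We write $s_1(T)\ge s_2(T)\ge\dots$ for the singular numbers, $\|T\|_e$ for the essential norm and $\sigma_e(T)$ for the essential spectrum. For a polynomial $q$ and a compact set $\Omega$ we put $\|q\|_\Omega=\max_\Omega|q|$.

\medskip

Macaev \cite{M} proved that an essentially selfadjoint operator on a complex Hilbert space has a non-trivial invariant subspace if
\begin{equation}\label{mac}
\sum_j s_j(T-T^*)/j<\infty .
\end{equation}
The method yields spectral subspaces (see \cite{LM}). Together with Lomonosov's theorem \cite{L}, which covers a one-point spectrum, it therefore gives a hyperinvariant subspace for each non-scalar $T$ satisfying (\ref{mac}). In real spaces Simoni\v c \cite{S} obtained invariant subspaces without condition (\ref{mac}), and Lomonosov and Shulman extended his result as follows.

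\begin{theorem}[\cite{LS}]\label{LS}
No commutative family of essentially selfadjoint operators on an infinite-dimensional real Hilbert space is transitive.
\end{theorem}

Among the possible strengthenings proposed in \cite{LS} are these two. Does an essentially selfadjoint operator on a real Hilbert space have a hyperinvariant subspace (question Q2)? Does an essentially normal operator, or at least a compact perturbation of a normal one, have an invariant subspace (question Q4)? For work on the complex version of the latter problem see \cite{Br,GJWZ}.

In 2026 the general hyperinvariant subspace problem was solved negatively by OpenAI \cite{O} (see also \cite{MT}), and the invariant subspace problem by Claude \cite{C} (see also \cite{T}). Badea \cite{B} constructed real and quasidiagonal transitive operators. Examples with other spectra are given and surveyed in \cite{BO}. The operators of \cite{O} and of \cite[Theorems A and B]{B} are quasinilpotent and not compact, so they are not essentially normal. We know of no earlier essentially normal counterexample to either problem.

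Our first result answers Q2, and does so in the whole range where (\ref{mac}) fails.

\begin{theorem}\label{A}
Let $\omega_1\ge\omega_2\ge\dots>0$ and $\sum_j\omega_j/j=\infty$. On an infinite-dimensional real or complex Hilbert space there is a non-scalar essentially selfadjoint operator $T$ which has no non-trivial hyperinvariant subspace and satisfies $s_j(T-T^*)\le\omega_j$ for all $j$.
\end{theorem}

By the {\it outer boundary} of a compact set $\Omega\subset\mathbb C$ we mean the boundary of the unbounded component of $\mathbb C\setminus\Omega$.

\begin{theorem}\label{B}
Let $\Omega\subset\mathbb C$ be a connected compact set containing a closed disc of positive radius which meets the outer boundary of $\Omega$. Then every normal operator on a complex Hilbert space with essential spectrum $\Omega$ has a transitive compact perturbation.
\end{theorem}

The negative answer to both forms of Q4 follows (Corollary \ref{real}).

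Both operators are limits of matrices obtained by successive enlargements and ever smaller perturbations. From \cite{C}, as presented in \cite{B,T}, we take two ideas: joining many copies of the previous matrix into one Jordan chain, and following a test operator through all later stages. The choice of finitely many polynomials by compactness goes back to Enflo and Read \cite{E,R}.

In \cite{C} the whole matrix is repeated at each stage, so its non-normality survives in the Calkin algebra. Here the old matrix occurs only once, and the added blocks are almost selfadjoint or almost normal. Their effect on a pair of vectors is controlled by Lemma \ref{sep}.

\section{Preliminary results}

The first lemma is a form of the unboundedness of triangular truncation outside the Macaev ideal (see \cite{GK}). For approximation of normal operators by nilpotents see \cite{H}.

\begin{lemma}\label{nil}
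Let $(\omega_j)$ be as in Theorem \ref{A} and $\eta>0$. There are real square matrices $N,D$ and a real unit vector $\xi$ such that $N$ is nilpotent and
$$0\le D\le1,\qquad D\xi=\xi,\qquad \|N-D\|<\eta,\qquad s_j(N-N^*)\le\eta\omega_j\ \text{ for all } j.$$
In particular $\|N\xi-\xi\|<\eta$ and $\|N^*\xi-\xi\|<\eta$.
\end{lemma}
\begin{proof}
By monotonicity $\sum_j\omega_{aj+b}/j=\infty$ for all integers $a\ge1$, $b\ge0$. For $r>2p$ consider the skew-symmetric circulant $r\times r$ matrix
$$E_{kl}=\frac2r\sum_{j=1}^p\omega_{4j}\sin\frac{2\pi j(k-l)}r .$$
Its non-zero singular numbers are $\omega_4,\omega_8,\dots,\omega_{4p}$, each taken twice. Let $Q$ be its strictly lower triangular part, so that $Q-Q^*=E$. If $h=r^{-1/2}(1,\dots,1)$, then as $r\to\infty$
$$\ip{Qh}{h}\to2\sum_{j=1}^p\omega_{4j}\int_0^1(1-s)\sin2\pi js\,ds=\sum_{j=1}^p\frac{\omega_{4j}}{\pi j}.$$
Hence $\rho=\|(Q+Q^*)/2\|$ can be made arbitrarily large, while $\|E\|\le\omega_1$.

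Put $N=\rho^{-2}Q^2$ and $D=\rho^{-2}((Q+Q^*)/2)^2$. Then $D\ge0$, $\|D\|=1$ and $\|N-D\|=O(1/\rho)$. Since $N-N^*=\rho^{-2}(QE+EQ^*)$, for large $\rho$ we have
$s_j(N-N^*)\le4\rho^{-1}s_{\lceil j/2\rceil}(E)\le4\rho^{-1}\omega_j$.
\end{proof}

\medskip

A {\it cell} is a nilpotent operator on a finite-dimensional space which has only one Jordan block. Its invariant subspaces form a chain, with one member of each dimension. An operator on $G=G_0\oplus\dots\oplus G_{m+1}$ is {\it triangular} if all the subspaces $G_i\oplus\dots\oplus G_{m+1}$ are invariant.

Every triangular nilpotent is a limit of triangular cells. Indeed, it is strictly lower triangular in a suitable orthonormal basis adapted to the decomposition, and it suffices to make all entries of the first subdiagonal non-zero.

\begin{lemma}\label{sep}
Let $Y$ be a triangular cell on $G=G_0\oplus\dots\oplus G_{m+1}$, and let $E,K$ be finite-dimensional Hilbert spaces. Let $J=m^{-1/2}\sum_{i=1}^mJ_i$, where $J_i:K\to E\otimes G_i$ are isometries. Suppose that $0\ne v\in K$, that $f,g,u\in E\otimes G$ satisfy $u-f-Jv\in E\otimes G_{m+1}$, and that
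$$\ip{(b\otimes Y^j)u}{g}=0\quad\text{for all operators $b$ on $E$ and all } j\ge1.$$
Then
$$\|J^*g\|\le\Big(\frac{\|f\|}{\|v\|}+\frac1{\sqrt m}\Big)\|g\|.$$
If $\|f\|<\|v\|$, then also $g\perp E\otimes G_{m+1}$.
\end{lemma}
\begin{proof}
As $J$ is an isometry, we may assume that $\|f\|<\|v\|$. Then there is a least $i\le m$ for which $u$ has a non-zero component in $E\otimes G_i$. In the preceding summands $f$ coincides with $-Jv$, so $\|f\|^2\ge(i-1)\|v\|^2/m$.

Expand $u$ in an orthonormal basis of $E$. One of the coefficients $u_0\in G$ lies outside $G_{>i}=G_{i+1}\oplus\dots\oplus G_{m+1}$. The invariant subspace of $Y$ generated by $u_0$ strictly contains $G_{>i}$, so the span of the vectors $Y^ju_0$, $j\ge1$, contains $G_{>i}$. Taking $b$ of rank one we obtain $g\perp E\otimes G_{>i}$. Hence $\|J^*g\|\le\sqrt{i/m}\,\|g\|$, and both assertions follow.
\end{proof}

\medskip

The remaining lemmas serve only for Theorem \ref{B}, and their scalars are complex.

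\begin{lemma}\label{jet}
Let $a$ belong to the outer boundary of a compact set $\Omega$, and let $\chi,r$ be polynomials with $\chi(a)\ne0$, $r(a)=0$. For any $k\ge1$ and $\delta>0$ there is a polynomial $q$ divisible by $\chi$ such that $q\equiv r \pmod{(z-a)^k}$ and $\|q\|_\Omega<\delta$.
\end{lemma}
\begin{proof}
By the Chinese remainder theorem we may assume that $\chi$ divides $r$. Every point of the outer boundary is a peak point for the uniform closure of the polynomials on $\Omega$, since this algebra is Dirichlet on the outer boundary \cite[Chapter II]{G}. So the algebra contains a function $\phi$ with $\phi(a)=1$ and $|\phi|<1$ on $\Omega\setminus\{a\}$.

Since $r(a)=0$, the functions $r\,(1-(1-\phi^n)^k)$ tend to zero uniformly on $\Omega$. Fix a large $n$, approximate $1-\phi^n$ by a polynomial $\psi$ with $\psi(a)=0$, and take $q=r\,(1-\psi^k)$.
\end{proof}

\begin{lemma}\label{first}
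Let $\Omega$ be a connected compact set containing the closed unit disc, and let $\eps>0$. Let $t,W$ be operators on a finite-dimensional space $F$ such that $\sigma(t)\subset[0,1)$, $W$ is invertible and $\|WtW^{-1}\|\le1$. Then there are a finite-dimensional space $G$, operators $R,Z$ on $G$ and an operator $B:F\to G$ with the following properties.

a) $R-1$ is a cell, and the operator $t^\sharp=\begin{pmatrix}t&0\\RB-Bt&R\end{pmatrix}$ satisfies $\|t^\sharp-t\oplus Z\|<\eps$.

b) $Z$ is the orthogonal sum of a contraction and of a normal operator whose spectrum is an $\eps$-dense subset of $\Omega$. Moreover $\|Z^*Z-ZZ^*\|<\eps$.

c) If $x\in F$, $f\in G$ and $\|f\|<\|Wx\|$, then $u=f+Bx\ne0$. If in addition $g\in G$ and $\ip{(R-1)^ju}{g}=0$ for all $j\ge1$, then
$$\|(BW^{-1})^*g\|\le\Big(\frac{\|f\|}{\|Wx\|}+\eps\Big)\|g\|.$$
\end{lemma}
\begin{proof}
Put $c=WtW^{-1}$. Let $U$ be its standard unitary dilation on $\ell^2(\mathbb Z,F)$, given by $(Uv)_j=v_{j-1}$ for $j\ne0,1$ and
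$$(Uv)_0=(1-cc^*)^{1/2}v_{-1}+cv_0,\qquad (Uv)_1=-c^*v_{-1}+(1-c^*c)^{1/2}v_0 .$$
Let $\Theta$ be the multiplication by $\max(0,1-|j|/l)$, and regard $Q=\Theta U\Theta$ as an operator on the coordinates $|j|<l$. It is a contraction, triangular for the decomposition into $j<0$, $j=0$, $j>0$, with middle block $c$. Since $\|U\Theta-\Theta U\|=O(1/l)$, we can fix $l$ so that $\|Q^*Q-QQ^*\|<\eps$.

Let $\eta>0$ be small. The open $\eta$-neighborhood of $\Omega$ is connected. So for each $z$ in a finite $\eps$-dense subset of $\Omega$ there is a polynomial $\psi_z$ which maps $[0,1]$ into this neighborhood, with $\psi_z(0)=1$ and $\psi_z(1)=z$. Take $m\ge\eps^{-2}$, and take $N,D,\xi$ in $\mathbb C^r$ from Lemma \ref{nil} with $\|N-D\|<\eta$ and all $\|\psi_z(N)-\psi_z(D)\|<\eta$. Let $G$ be the space of the operator
$$R_0=\big[(1+(Q-1)\otimes N)\otimes1_{\mathbb C^m}\big]\oplus\bigoplus_z\psi_z(N).$$
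To obtain $Z$, replace $N$ by $D$ and move each eigenvalue of the normal matrices $\psi_z(D)$ to a nearest point of $\Omega$. The first summand of $Z$ is an orthogonal sum of operators $1-d+dQ$ with $0\le d\le1$, so b) holds. Also $\|R_0-Z\|\le2\eta$.

Let $\delta_i$ be the standard basis of $\mathbb C^m$. Let $G_0$ be the part of the first summand with $j<0$. For $1\le i\le m$ let $G_i=F\otimes\mathbb C^r\otimes\delta_i$ be the parts with $j=0$, and let $G_{m+1}$ be the rest of $G$. The operator $R_0-1$ is a triangular nilpotent. Choose a triangular cell $R-1$ with $\|R-R_0\|<\eta$.

Put $Jv=m^{-1/2}\sum_iv\otimes\xi\otimes\delta_i$, and let $P$ be the orthogonal projection onto $G_{m+1}^\perp$. Then $\|PRJ-Jc\|\le3\eta$. Since $R$ and $t$ have disjoint spectra, the equation
$$RB-Bt=(PRJ-Jc)W$$
has a solution $B$, and a) holds if $\eta$ is small.

As $PR=PRP$, both $PB$ and $JW$ solve the same equation with $R$ replaced by its compression to $G_{m+1}^\perp$. That equation has a unique solution, so $PB=JW$. In particular $Pu=Pf+JWx\ne0$ in c). Lemma \ref{sep}, with $E=\mathbb C$ and $v=Wx$, gives $Pg=g$ and the required bound for $(BW^{-1})^*g=J^*g$.
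\end{proof}

\medskip

Note that $t^\sharp$ is similar to $t\oplus R$. For every polynomial $p$,
\begin{equation}\label{poly}
p(t^\sharp)(x,f)=\big(p(t)x,\ p(R)(f+Bx)-Bp(t)x\big).
\end{equation}

\begin{lemma}\label{second}
In the setting of Lemma \ref{first} let $\tau>0$. There are a positive contraction $D'$ on a finite-dimensional space $G'$ and an operator $t^\flat$ on $F\oplus G\oplus G'$ such that $\sigma(t^\flat)=\sigma(t)\cup\{1\}$, $\|t^\flat-t^\sharp\oplus D'\|<\tau$, and the following holds. If $0<\theta<1$, if $e\in F$ is a unit vector and if $x'=(x,f,h)$ satisfies $f+Bx\ne0$, then there is a polynomial $p$ with
$$p(1)=0,\qquad \|p\|_{[0,1]}\le1,\qquad \|p(\theta t^\flat)x'-(e,-Be,0)\|<\tau .$$
\end{lemma}
\begin{proof}
Let $0<\eta<\tau$. For $y\ne0$ the rational function $(t^*-s)^{-1}y$ has a pole in $[0,1)$, so it is not square integrable on $[0,1]$. By compactness of the unit sphere, there is a finite union $I\subset[0,1]\setminus\sigma(t)$ of closed intervals with $\int_I(t-s)^{-1}(t^*-s)^{-1}ds>\eta^{-4}$. The same inequality holds for a Riemann sum, with nodes $d_1,\dots,d_k\in I$ and weights $\mu_i>0$, $\sum\mu_i\le1$.

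On $F^k$ put $D_0=\bigoplus d_i1_F$ and $A_0(h_1,\dots,h_k)=\eta\sum\mu_i^{1/2}(t-d_i)^{-1}h_i$. Then
$$\|tA_0-A_0D_0\|\le\eta,\qquad A_0A_0^*\ge\eta^{-2}.$$
Take $N,D,\xi$ in $\mathbb C^r$ from Lemma \ref{nil}. On $G'=F^k\otimes\mathbb C^r$ put $D'=1+(D_0-1)\otimes D$ and $A(h\otimes\zeta)=\ip{\zeta}{\xi}A_0h$. Let $V-1$ be a cell close to $(D_0-1)\otimes N$. If the approximations are good enough, then
$$\|V-D'\|<\eta,\qquad \|tA-AV\|<2\eta,\qquad AA^*\ge\eta^{-2}.$$

Choose $\gamma:G\to G'$ with $\|\gamma\|,\|A\gamma\|<\eta$ so that $Y=\begin{pmatrix}R&0\\ \gamma&V\end{pmatrix}$ equals $1$ plus a cell. For this it suffices to fill the one missing subdiagonal entry in triangularizing bases. Define
$$L_1(v,u,h)=(v,u-Bv,h),\qquad L_2(v,u,h)=(v+Ah,u,h),\qquad t^\flat=L_1L_2(t\oplus Y)L_2^{-1}L_1^{-1}.$$
The operator $L_2(t\oplus Y)L_2^{-1}$ differs from $t\oplus R\oplus D'$ by the entries $A\gamma$, $AV-tA$, $\gamma$ and $V-D'$. The norms of $L_1^{\pm1}$ do not depend on $\eta$, so $\|t^\flat-t^\sharp\oplus D'\|<\tau$ for small $\eta$.

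Write $e=Ah_e$ with $\|h_e\|\le\eta$. We have $L_2^{-1}L_1^{-1}x'=(x-Ah,u,h)$ with $u=f+Bx\ne0$. Since $Y-1$ is a cell and $G'$ is invariant, there is a polynomial $p_0$ with $p_0(1)=0$ and $p_0(Y)(u,h)=(0,h_e)$. Apply Lemma \ref{jet} to the set $[0,1]$, the point $\theta$, the polynomial $p_0(z/\theta)$ and $\chi(z)=(z-1)\det(z-\theta t)$. We get $p$ with $p(1)=0$, $\|p\|_{[0,1]}\le1$, $p(\theta t)=0$ and $p(\theta Y)=p_0(Y)$. Hence $p(\theta t^\flat)x'=L_1L_2(0,0,h_e)=(e,-Be,h_e)$.
\end{proof}

\section{Main results}

{\bf The proof of Theorem \ref{A}.} We construct finite-dimensional Hilbert spaces $F_0\subset F_1\subset\dots$ over $\mathbb K$, finite sets $\Lambda_n\subset(0,1)$, orthogonal sums
$$K_n=\bigoplus_{\lambda\in\Lambda_n}\bigoplus_{l=0}^nK_n(\lambda,l)$$
and invertible operators $W_n:F_n\to K_n$. Let $S_n$ be the operator equal to $\lambda$ on $K_n(\lambda,l)$, and put $t_n=W_n^{-1}S_nW_n$.

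Let $\mathcal A_n$ be the algebra of operators mapping each $K_n(\lambda,l)$ into $\bigoplus_{l'\le l}K_n(\lambda,l')$. Let $\mathcal N_n\subset\mathcal A_n$ be defined in the same way with $l'<l$. All these operators commute with $S_n$.

Step $n$ starts with a number $\eps_n>0$ and produces a constant $M_n$. We take $\eps_n\le2^{-n-3}$ with $\eps_nM_l\le2^{-n}$ for $1\le l<n$, and we maintain the inequalities
\begin{equation}\label{ind}
\|W_n\|\le1+2(\eps_1+\dots+\eps_n)\le2,\qquad s_j(t_n-t_n^*)<\omega_j\ \text{ for all } j.
\end{equation}
At the start $F_0=K_0=\mathbb K^2$, $W_0=1$ and $t_0={\rm diag}(1/4,3/4)$.

\medskip

{\it The inductive step.} We omit the index $n$, replace $n+1$ by a prime, and write $\eps=\eps_{n+1}$, $k=\dim F$. The choices are made in the following order.

(i) Let $C$ act on $K(\lambda,l)$ as the scalar $c^{l+1}$. For small $c>0$ we have $\|C\|\le\eps$ and
\begin{equation}\label{C}
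\|C^{-1}aC\|\le2\|a\|\quad(a\in\mathcal A),\qquad \|C^{-1}aC\|\le\eps\|a\|\quad(a\in\mathcal N).
\end{equation}
Fix also an integer $m\ge|\Lambda|\eps^{-2}$ and put $q=km|\Lambda|^2$.

(ii) Take $N,D,\xi$ in $\mathbb K^r$ from Lemma \ref{nil}, applied to the sequence $(\omega_{qj+3k})_{j\ge1}$ and a small $\eta<1$. Let $G_1,\dots,G_m$ be copies of $\bigoplus_{\mu\in\Lambda}\mathbb K^r$, and let $\xi_{i\mu}\in G_i$ be the copy of $\xi$ in the summand $\mu$. Put $d=m|\Lambda|r$.

(iii) Choose an integer $p>d$ so large that
\begin{equation}\label{p}
2\sqrt{d/p}\,\big(1+2\sqrt{|\Lambda|}\big)\max(\|W^{-1}\|,\|C^{-1}\|)\le\eps .
\end{equation}
Put $G_0=0$, and add a summand $G_{m+1}$ so that $G=G_1\oplus\dots\oplus G_{m+1}$ has dimension $p$. Writing $v_\mu$ for the component of $v\in K$ in $\ker(S-\mu)$, define an isometry $J:K\to K\otimes G$ by
$$Jv=m^{-1/2}\sum_{i=1}^m\sum_{\mu\in\Lambda}v_\mu\otimes\xi_{i\mu}.$$
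Then $Ja=(a\otimes1)J$ for $a\in\mathcal A$. For $\lambda\in\Lambda$ let $Y_\lambda^0$ act as $\bigoplus_\mu(\mu-\lambda)N$ on each of $G_1,\dots,G_m$ and as $0$ on $G_{m+1}$. We have
\begin{equation}\label{int}
\|(1\otimes(\lambda+Y^0_\lambda))J-JS\|\le\eta .
\end{equation}

(iv) Choose triangular cells $Y_\lambda$ close to $Y_\lambda^0$.

(v) Choose a small vector $\nu\in\mathbb R^p$ for which the numbers $\lambda+\nu_i$ are distinct and lie in $(0,1)$. They form $\Lambda'$. Let $R_\lambda=Y_\lambda+{\rm diag}(\nu)$, in a basis in which $Y_\lambda$ is strictly lower triangular. Take invertible operators $X_\lambda:G\to\mathbb K^p$ with $X_\lambda R_\lambda X_\lambda^{-1}={\rm diag}(\nu)$, scaled so that $3\sqrt{|\Lambda|}\,\|X_\lambda\|\le\eps$.

\medskip

Let $\delta_i$ be the standard basis of $\mathbb K^p$ and $h=p^{-1/2}\sum\delta_i$. Put
$$F'=F\oplus(K\otimes h^\perp)\oplus\bigoplus_{\lambda\in\Lambda}(K\otimes G),\qquad
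K'=(K\otimes\mathbb K^p)\oplus\bigoplus_{\lambda\in\Lambda}(K\otimes\mathbb K^p).$$
For $l\le n$ let $K'(\lambda+\nu_i,l)$ be the subspace $K(\lambda,l)\otimes\delta_i$ of the first summand. Let $K'(\lambda+\nu_i,n+1)$ be the subspace $K\otimes\delta_i$ of the summand with index $\lambda$.

We write vectors of $F'$ as $x'=(x,f)$ with $f=(f_0,(f_\lambda))$, and similarly $y'=(y,g)$. Define
$$W'x'=\Big(Wx\otimes h+(C\otimes1)f_0,\ \big((1\otimes X_\lambda)u_\lambda\big)_\lambda\Big),\qquad u_\lambda=f_\lambda+JWx .$$
Then $W'$ is invertible, $\|W'\|\le\|W\|+2\eps$, and
\begin{equation}\label{mono}
\|W'x'\|\ge\|Wx\|.
\end{equation}

As $Y_\lambda\to Y_\lambda^0$ and $\nu\to0$, the operator $t'$, which does not depend on the $X_\lambda$, tends to
$$t^0=\Big[t\oplus(S\otimes1)\oplus\bigoplus_\lambda1\otimes(\lambda+Y_\lambda^0)\Big]+\Gamma .$$
Here $\Gamma x'$ has the components $[(1\otimes(\lambda+Y^0_\lambda))J-JS]Wx$ in the last summands and no others. Thus ${\rm rank}\,\Gamma\le k$, and $\|\Gamma\|\le2\sqrt{|\Lambda|}\,\eta$ by (\ref{int}).

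The operator $t^0-t^{0*}$ is the sum of $(t-t^*)\oplus0$, of $\Gamma-\Gamma^*$, and of an orthogonal sum of zero and $q$ blocks $(\mu-\lambda)(N-N^*)$. The first two terms have total rank at most $3k$. So for $j>3k$
$$s_j(t^0-t^{0*})\le s_{\lceil(j-3k)/q\rceil}(N-N^*)\le\eta\omega_j<\omega_j.$$
For $j\le3k$ the inequality $s_j(t^0-t^{0*})<\omega_j$ follows from (\ref{ind}) if $\eta$ is small, independently of $p$. Only finitely many of these strict inequalities are non-trivial, so they hold for $t'$ if the perturbations in (iv) and (v) are small. Replacing $N$ by $D$, we see that we can also arrange
\begin{equation}\label{close}
\|t'-t\oplus Z'\|\le\eps
\end{equation}
with an operator $0\le Z'\le1$ on $F'\ominus F$.

\medskip

{\it Two properties of the step.} Call $x'=(x,f)$ {\it regular} if $\|x'\|\le1$, $\|Wx\|\ge\eps$ and $\|f\|\le\|Wx\|/2$. The regular vectors form a compact set which does not depend on $\nu$. We claim that the following holds if $\nu$ is small enough.

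\medskip

(P1) {\it If $x'$ is regular, $\|y'\|\le1$ and $|\ip{W'^{-1}aW'x'}{y'}|\le2\|a\|$ for all $a\in\mathcal A'$, then}
$$\sum_\lambda\|J^*g_\lambda\|\le\frac{\|f\|\,\|g\|}{\|Wx\|}+2\eps .$$

(P2) {\it There is $M'$ such that for each regular $x'$ and each unit vector $e\in F$ some $a\in\mathcal N'$ satisfies}
$$\|a\|\le M',\qquad\|aW'x'\|\le2,\qquad\|W'^{-1}aW'x'-(e,0,(-JWe)_\lambda)\|\le\eps .$$

To prove (P1), let $b$ be an operator on $K$ and $j\ge1$. Let $a$ act as $b\otimes{\rm diag}(\nu)^j$ on the summand of $K'$ with index $\lambda$, and as zero elsewhere. Then $a\in\mathcal A'$, and the hypothesis gives
$$|\ip{(b\otimes R_\lambda^j)u_\lambda}{g_\lambda}|\le2\|b\|\max_i|\nu_i|^j .$$
Suppose that (P1) fails along a sequence $\nu\to0$, and pass to a limit of the offending pairs $x',y'$. The limit satisfies $\ip{(b\otimes Y_\lambda^j)u_\lambda}{g_\lambda}=0$ for all $b,j,\lambda$. By Lemma \ref{sep} and the Cauchy--Schwarz inequality it satisfies the conclusion of (P1) with $\sqrt{|\Lambda|/m}\le\eps$ in place of $2\eps$. This is a contradiction.

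To prove (P2), write $(1\otimes X_\lambda)u_\lambda=\sum_iz_{\lambda i}\otimes\delta_i$. If $d$ of the vectors $z_{\lambda1},\dots,z_{\lambda p}$ vanish, then $u_\lambda\in K\otimes L$ for an invariant subspace $L$ of $R_\lambda$ of codimension $d$. The only such subspace for $Y_\lambda$ is $G_{m+1}$. By compactness of the Grassmannian, all these $L$ tend to $G_{m+1}$ as $\nu\to0$. But for regular $x'$ we have $\|u_\lambda\|\le3$ and
$${\rm dist}(u_\lambda,K\otimes G_{m+1})\ge\|Wx\|-\|f\|\ge\eps/2.$$
So for small $\nu$ fewer than $d$ of the vectors vanish.

Fix $\nu$ and the $X_\lambda$. The $d$-th smallest of the numbers $\|z_{\lambda 1}\|,\dots,\|z_{\lambda p}\|$ is a positive continuous function of the regular vector $x'$. Hence there is $\kappa>0$ such that each set $I_\lambda=\{i:\|z_{\lambda i}\|\ge\kappa\}$ always has more than $p-d$ elements.

For $i\in I_\lambda$ let $a$ act on $K'(\lambda+\nu_i,n+1)$ as the operator of least norm sending $z_{\lambda i}\otimes\delta_i$ to the vector $p^{-1/2}(We)_\lambda\otimes\delta_i$ of the first summand of $K'$. Let $a=0$ on all the other spaces $K'(\cdot,\cdot)$. Then $a\in\mathcal N'$ and $\|a\|\le M':=2/\kappa$.

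We have $aW'x'=(z,0)$, where $\|z\|\le2$ and $\|z-We\otimes h\|\le2\sqrt{d/p}$. Also $W'^{-1}(We\otimes h,0)=(e,0,(-JWe)_\lambda)$. The norm of $W'^{-1}$ on the first summand of $K'$ is at most $(1+2\sqrt{|\Lambda|})\max(\|W^{-1}\|,\|C^{-1}\|)$. Now (\ref{p}) gives (P2).

\medskip

{\it Extension of operators.} For $a\in\mathcal A$ define two elements of $\mathcal A'$ of norm $\|a\|$:
$$a^+=(a\otimes1)\oplus\bigoplus_\lambda(a\otimes1),\qquad a^\circ=(a\otimes1)\oplus0 .$$
If $a\in\mathcal N$, then $a^\circ\in\mathcal N'$. The definition of $W'$ and the identity $Ja=(a\otimes1)J$ give
\begin{align}
W'^{-1}a^+W'&=W^{-1}aW\oplus(C^{-1}aC\otimes1)\oplus\textstyle\bigoplus_\lambda(a\otimes1),\label{plus}\\
W'^{-1}a^\circ W'x'&=\big(W^{-1}aWx,\ (C^{-1}aC\otimes1)f_0,\ (-JaWx)_\lambda\big),\label{circ}\\
\|a^\circ W'x'\|&\le\|aWx\|+\eps\|a\|\,\|x'\|.\label{grow}
\end{align}

{\it The limit operator.} Let $H$ be the completion of $\bigcup F_n$. By (\ref{close}) the operators $t_n\oplus Z_{n+1}\oplus Z_{n+2}\oplus\cdots$ converge in norm to an operator $T$. It differs from the selfadjoint operator $t_0\oplus Z_1\oplus Z_2\oplus\cdots$ by a compact operator of norm at most $1/8$. So $T$ is essentially selfadjoint and is not a scalar. By (\ref{ind}), $s_j(T-T^*)\le\omega_j$.

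Let $a\in\mathcal A_n$. Repeating the extension $a\mapsto a^+$ and using (\ref{plus}) and (\ref{C}), we obtain an operator
$$\widehat a=W_n^{-1}aW_n\oplus\widetilde a\quad\text{on } H=F_n\oplus F_n^\perp,\qquad\|\widetilde a\|\le2\|a\|.$$
It commutes with $t_l\oplus0$ for all $l\ge n$. These operators tend strongly to $T$, so $\widehat a$ commutes with $T$.

Suppose that $T$ has a non-trivial hyperinvariant subspace. Take a unit vector $x$ in it and a unit vector $y$ orthogonal to it. Let $x_n,y_n$ be their projections to $F_n$, and put $\varphi_n(a)=\ip{W_n^{-1}aW_nx_n}{y_n}$. Since $\ip{\widehat ax}{y}=0$,
\begin{equation}\label{tail}
|\varphi_n(a)|\le2\|a\|\,\|x-x_n\|\,\|y-y_n\|\qquad(a\in\mathcal A_n).
\end{equation}
By (\ref{mono}) there is $\alpha>0$ with $\|W_nx_n\|\ge\alpha$ for all large $n$. So for all large $n$ the vector $x_n$ is regular, and (P1) applies to $x_n,y_n$. Its right-hand side is at most
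\begin{equation}\label{beta}
\beta_n=\alpha^{-1}\|x_n-x_{n-1}\|\,\|y_n-y_{n-1}\|+2\eps_n,\qquad\text{and}\quad\sum_n\beta_n<\infty .
\end{equation}

Fix a unit vector $e\in\bigcup F_n$ with $\ip ey\ne0$. For large $n$ let $a_n\in\mathcal N_n$ be given by (P2) for $x_n$ and $e$. Then
$$|\varphi_n(a_n)-\ip ey|\le2\beta_n+\eps_n .$$
For $l>n$ put $a_l=a_{l-1}^\circ$, so that $\|a_l\|\le M_n$. By (\ref{grow}), $\|a_lW_lx_l\|\le2+\sum_{j>n}\eps_jM_n\le3$. Now (\ref{circ}), (\ref{C}) and (P1) give
$$|\varphi_l(a_l)-\varphi_{l-1}(a_{l-1})|\le\eps_lM_n+3\beta_l\le2^{-l}+3\beta_l .$$
By (\ref{tail}), $\varphi_l(a_l)\to0$ as $l\to\infty$. Therefore $|\ip ey|\le\sum_{l\ge n}(2^{-l}+3\beta_l)$ for all large $n$, which is impossible. $\blacksquare$

\bigskip

{\bf The proof of Theorem \ref{B}.} After an affine change of variable, $\Omega$ contains the closed unit disc and $1$ lies on its outer boundary. It suffices to construct one transitive essentially normal operator $T$ with $\sigma_e(T)=\Omega$. Indeed, neither $T$ nor $T^*$ then has eigenvalues, so ${\rm ind}(T-\lambda)=0$ for $\lambda\notin\Omega$. By the Brown--Douglas--Fillmore theorem \cite{BDF}, essentially normal operators with the same essential spectrum and the same indices are unitarily equivalent modulo compact operators.

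We construct finite-dimensional spaces $F_0\subset F_1\subset\dots$ and operators $t_n,W_n$ on $F_n$, with $W_n$ invertible, such that
$$\sigma(t_n)\subset[0,1),\qquad\|W_n\|\le1,\qquad\|W_nt_nW_n^{-1}\|\le1 .$$
We also construct increasing finite sets $\mathcal P_n$ of polynomials $p$ with $p(1)=0$ and $\|p\|_{[0,1]}\le1$. At the start $F_0=\mathbb C$, $t_0=0$, $W_0=1$, $\mathcal P_0=\emptyset$ and $\eps_1=1/4$. We shall have $\eps_{n+1}\le\eps_n/4$ and
\begin{equation}\label{close2}
\|t_n-t_{n-1}\oplus Z_n\|\le2\eps_n ,
\end{equation}
where $Z_n$ has property b) of Lemma \ref{first} with $\eps=\eps_n$. By von Neumann's inequality,
\begin{equation}\label{vN}
\|q(Z_n)\|\le\|q\|_\Omega\quad\text{for all polynomials } q.
\end{equation}
In particular the operators $t_n$, and the operators $t^\sharp$ below, have norm at most $\rho=1+\max_\Omega|z|$.

\medskip

{\it The inductive step.} Omit the index $n-1$ and write $\eps=\eps_n$. Apply Lemma \ref{first}. Let $\mathcal R$ be the compact set of all $(x,f)$ in the unit ball of $F\oplus G$ with $\|Wx\|\ge\eps$ and $\|f\|\le\|Wx\|/2$. Write $u=f+Bx$.

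There is $\delta>0$ such that, for $(x,f)\in\mathcal R$ and $\|g\|\le1$, the inequalities
\begin{equation}\label{eq}
|\ip{(R-1)^ju}{g}|\le2\delta\qquad(1\le j<\dim G)
\end{equation}
imply
\begin{equation}\label{cons}
\|(BW^{-1})^*g\|\le\frac{\|f\|\,\|g\|}{\|Wx\|}+2\eps,\qquad|\ip{p(R)u}{g}|\le\eps\quad(p\in\mathcal P).
\end{equation}
This follows by compactness. Indeed, if (\ref{eq}) holds with $\delta=0$, then both inequalities in (\ref{cons}) are strict, by Lemma \ref{first} c) and because $p(1)=0$.

By Lemma \ref{jet} there are polynomials $q_j$, $1\le j<\dim G$, with
$$q_j(t)=0,\qquad q_j(R)=(R-1)^j,\qquad\|q_j\|_\Omega\le\delta .$$
Choose $0<\eta\le\eps$ so that, for any operators $A_1,A_2$ of norm at most $\rho$ with $\|A_1-A_2\|\le2\eta$,
\begin{equation}\label{cont}
\|q_j(A_1)-q_j(A_2)\|\le\delta\ \text{ for all } j,\qquad\|p(A_1)-p(A_2)\|\le\eps\ \text{ for } p\in\mathcal P .
\end{equation}
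Put $\eps_{n+1}=\eta/4$ and $\theta=1-\eta/(2\rho)$.

Since $R-1$ is nilpotent, there is an invertible $X$ on $G$ with $\|XRX^{-1}\|<1/\theta$. Multiplying $X$ by a small scalar, we obtain $\|X\|\le1$, $\|XB\|\le1$ and
$$\|(W\oplus X)t^\sharp(W\oplus X)^{-1}\|<1/\theta,\qquad\|(0\oplus X)p(t^\sharp)\|\le\eps\quad(p\in\mathcal P).$$
Now apply Lemma \ref{second} with $\tau\le\eta/2$, and put
$$F_n=F\oplus G\oplus G',\qquad t_n=\theta t^\flat,\qquad W_n=W\oplus X\oplus\eps1_{G'},\qquad Z_n=Z\oplus D'.$$
The norms of $W_n^{\pm1}$ do not depend on $\tau$, so $\|W_nt_nW_n^{-1}\|\le1$ if $\tau$ is small. Also $\sigma(t_n)\subset[0,1)$ and $\|t_n-t^\sharp\oplus D'\|\le\eta$, which gives (\ref{close2}).

By Lemma \ref{second} and compactness we can enlarge $\mathcal P$ to a finite set $\mathcal P_n$ with the following property. For each $x'=(x,f,h)$ in the unit ball of $F_n$ with $(x,f)\in\mathcal R$, and each unit vector $e\in F$, some $p\in\mathcal P_n$ satisfies
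\begin{equation}\label{create}
\|p(t_n)x'-(e,-Be,0)\|<\eps,\qquad\text{and hence}\quad\|W_np(t_n)x'\|\le3 .
\end{equation}

We record two estimates for the old polynomials $p\in\mathcal P$. Let $x'=(x,f,h)$ and $y'=(y,g,h')$ lie in the unit ball of $F_n$. By (\ref{cont}) and the choice of $W_n$,
\begin{equation}\label{grow2}
\|W_np(t_n)x'\|\le\|Wp(t)x\|+3\eps .
\end{equation}
If (\ref{cons}) holds, then (\ref{cont}) and (\ref{poly}) give
\begin{equation}\label{incr}
|\ip{p(t_n)x'}{y'}-\ip{p(t)x}{y}|\le\|Wp(t)x\|\Big(\frac{\|f\|\,\|g\|}{\|Wx\|}+2\eps\Big)+\|h\|\,\|h'\|+2\eps .
\end{equation}

{\it The limit operator.} On the completion $H$ of $\bigcup F_n$ the operators $t_n\oplus Z_{n+1}\oplus Z_{n+2}\oplus\cdots$ converge in norm to a compact perturbation $T$ of $0\oplus Z_1\oplus Z_2\oplus\cdots$. By Lemma \ref{first} b), $T$ is essentially normal and $\sigma_e(T)=\Omega$.

Suppose that $T$ is not transitive. Then there are unit vectors $x,y$ with $\ip{q(T)x}{y}=0$ for all polynomials $q$. Let $x_n,y_n$ be their projections to $F_n$. The sequence $\|W_nx_n\|$ is non-decreasing, so it is eventually at least some $\alpha\in(0,1]$. Define the summable sequence $\beta_n$ by (\ref{beta}).

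Let $n$ be large, use the notation of step $n$, and write $x_n=(x_{n-1},f,h)$, $y_n=(y_{n-1},g,h')$. Then $(x_{n-1},f)\in\mathcal R$. The operator $T$ is within $2\eta$ of $t^\sharp\oplus D'\oplus Z_{n+1}\oplus\cdots$. So (\ref{poly}), (\ref{cont}), (\ref{vN}) and the equality $\ip{q_j(T)x}{y}=0$ yield
$$|\ip{(R-1)^ju}{g}|=|\ip{q_j(t^\sharp)(x_{n-1},f)}{(y_{n-1},g)}|\le2\delta .$$
Thus (\ref{cons}) and (\ref{incr}) hold for $x_n,y_n$ at all sufficiently late steps.

Fix a unit vector $e\in\bigcup F_n$ with $\ip ey\ne0$. For large $n$ take $p\in\mathcal P_n$ satisfying (\ref{create}) for $x_n$ and $e$, and put $\varphi_l=\ip{p(t_l)x_l}{y_l}$. By (\ref{cons}), $|\varphi_n-\ip ey|\le\beta_n+\eps_n$. By (\ref{grow2}), $\|W_lp(t_l)x_l\|\le4$ for all $l\ge n$. Hence (\ref{incr}) gives $|\varphi_l-\varphi_{l-1}|\le5\beta_l$ for $l>n$.

Since $\varphi_l\to\ip{p(T)x}{y}=0$, we get $|\ip ey|\le5\sum_{l\ge n}\beta_l$ for all large $n$. This is a contradiction. $\blacksquare$

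\begin{corollary}\label{iff}
Let $A$ be a normal operator on a complex Hilbert space such that $\sigma_e(A)$ has non-empty interior and connected complement. Then $A$ has a transitive compact perturbation if and only if $\sigma_e(A)$ is connected.
\end{corollary}
\begin{proof}
The largest closed disc in $\sigma_e(A)$ centered at a given interior point meets the boundary, which here is the outer boundary. So Theorem \ref{B} gives sufficiency. Conversely, let $T$ be transitive. Then $T$ and $T^*$ have no eigenvalues, so $\sigma_e(T)=\sigma(T)$. This set is connected, because $T$ has no non-trivial Riesz projections.
\end{proof}

\medskip

The next corollary answers Q4. It also shows that in Theorem \ref{LS} the essential spectrum cannot be allowed to leave the real axis even slightly, although essential normality is retained. The passage to real scalars is that of \cite[Proposition 1.2]{B}.

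\begin{corollary}\label{real}
For every $\eps>0$ there is a transitive operator $T$ on an infinite-dimensional real Hilbert space such that $T$ is a compact perturbation of a normal operator, $\|T-T^*\|_e\le\eps$, and $(T+T^*)/2$ has essential spectrum $[0,1]$.
\end{corollary}
\begin{proof}
Let $\Omega$ be the rectangle $0\le{\rm Re}\,z\le1$, $\eps/4\le{\rm Im}\,z\le\eps/2$, and let $T$ be given by Theorem \ref{B}. Then $\sigma(T)=\Omega$. By Runge's theorem there are polynomials $p_n$ tending to $i$ uniformly near $\Omega$ and to $-i$ uniformly near its mirror image in the real axis. Replacing $p_n(z)$ by $(p_n(z)+\overline{p_n(\bar z)})/2$, we make their coefficients real.

Since $p_n(T)\to i1$ in norm, every real invariant subspace of $T$ is a complex subspace. So $T$ is transitive on the underlying real Hilbert space. The other properties follow from the choice of $\Omega$.
\end{proof}

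\section{Concluding remarks and problems}

We have not settled the main question Q1 of \cite{LS}, whether Theorem \ref{LS} holds in complex spaces, nor the related questions Q3 and Q5. It is observed in \cite{LS} that a positive answer to Q2 would imply a positive answer to Q1. Theorem \ref{A} closes this approach.

Each construction stops short of Q1 for a definite reason. In Theorem \ref{A} the operators $S_n$ have multiple eigenvalues, and the transitive family $\{\widehat a\}$ is not commutative. In Theorem \ref{B} the matrices $W_nt_nW_n^{-1}$ have non-trivial Jordan blocks, and we use a disc inside $\Omega$ to dilate them.

\bigskip

Problem 1. Is the conclusion of Theorem \ref{B} true when $\Omega$ is a segment? This would give a negative answer to Q1.

\bigskip

Problem 2. Is it true when $\Omega$ is a circle?

\begin{thebibliography}{99}

\bibitem{B} C. Badea, Quasinilpotent and quasidiagonal operators without invariant subspaces on real and complex Hilbert spaces, arXiv:2612.11974.

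\bibitem{BO} C. Badea, R. O'Loughlin, On the third problem of Halmos: a counterexample with annular spectrum, arXiv:2612.39388.

\bibitem{BDF} L. G. Brown, R. G. Douglas, P. A. Fillmore, Unitary equivalence modulo the compact operators and extensions of $C^*$-algebras, Lecture Notes in Math. 345, Springer, 1973, 58--128.

\bibitem{Br} S. W. Brown, Lomonosov's theorem and essentially normal operators, New Zealand J. Math. 23 (1994), 11--18.

\bibitem{C} Claude (Anthropic), A counterexample to the invariant subspace problem on $\ell^2$, preprint, Hexagon 2612.00240v1, 2026.

\bibitem{E} P. Enflo, On the invariant subspace problem for Banach spaces, Acta Math. 158 (1987), 213--313.

\bibitem{G} T. W. Gamelin, Uniform algebras, Prentice-Hall, 1969.

\bibitem{GK} I. C. Gohberg, M. G. Krein, Theory and applications of Volterra operators in Hilbert space, Amer. Math. Soc., 1970.

\bibitem{GJWZ} K. Guo, C. Jiang, P. Wang, Z. Zhu, Invariant subspace problem for trace-class perturbations of subnormal operators, arXiv:2611.28933.

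\bibitem{H} D. A. Herrero, Normal limits of nilpotent operators, Indiana Univ. Math. J. 23 (1974), 1097--1108.

\bibitem{L} V. I. Lomonosov, Invariant subspaces for the family of operators which commute with a completely continuous operator, Funct. Anal. Appl. 7 (1973), 213--214.

\bibitem{LS} V. I. Lomonosov, V. S. Shulman, Some remarks on invariant subspaces in real Banach spaces (revised version), arXiv:2209.10921.

\bibitem{LM} Yu. I. Lyubich, V. I. Macaev, On operators with a separable spectrum, Mat. Sb. 56 (1962), 433--468.

\bibitem{M} V. I. Macaev, A class of completely continuous operators, Dokl. Akad. Nauk SSSR 139 (1961), 548--551.

\bibitem{MT} V. M\"uller, Yu. Tomilov, On the AI's solution to the hyperinvariant subspace problem, arXiv:2612.00340.

\bibitem{O} OpenAI, Backward intertwiners and a transitive commutant, preprint, 2026, github.com/openai/math.

\bibitem{R} C. J. Read, A solution to the invariant subspace problem, Bull. London Math. Soc. 16 (1984), 337--401.

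\bibitem{S} A. Simoni\v c, An extension of Lomonosov's techniques to non-compact operators, Trans. Amer. Math. Soc. 348 (1996), 975--995.

\bibitem{T} T. Tao, A motivated explanation of the negative solution to the invariant subspace problem, arXiv:2612.21477.

\end{thebibliography}

\end{document}
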